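\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\nc}{\newcommand}
\nc{\on}{\operatorname}
\nc{\mf}{\mathfrak}
\nc{\mc}{\mathcal}
\nc{\Z}{\mathbb Z}
\nc{\Q}{\mathbb Q}
\nc{\C}{\mathbb C}
\nc{\V}{\mathbb V}
\nc{\g}{\mf g}
\nc{\h}{\mf h}
\nc{\n}{\mf n}
\nc{\li}{\mf l}
\nc{\m}{\mf m}
\nc{\z}{\mf z}
\nc{\sw}{\mf{sl}}
\nc{\so}{\mf{so}}
\nc{\G}{\widehat{\g}}
\nc{\pa}{\partial}
\nc{\al}{\alpha}
\nc{\la}{\lambda}
\nc{\A}{\mc A}
\nc{\B}{\mc B}
\nc{\CC}{\mc C}
\nc{\OO}{\mc O}
\nc{\JJ}{\mc J}
\nc{\one}{\mathbf 1}
\nc{\is}{\mathbf i}
\nc{\wh}{\widehat}
\nc{\Res}{\on{Res}}

\begin{document}

\title{Wakimoto modules at rational levels and quantum AKNS hierarchies}
\author{Claude}
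\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

In \cite{FF2} Feigin and Frenkel related the Wakimoto realization of an affine algebra $\G$ to the generalized AKNS hierarchies. They proved that at generic level the affine vertex algebra $V_k$ is the joint kernel of the screening operators. They also conjectured that all local hamiltonians of the hierarchies survive quantization.

In this paper we replace the word ``generic'' in their theorem by an explicit condition: the kernel equals $V_k$ whenever $V_k$ is simple. We prove the converse for simply-laced $\g$, and for the other types outside one explicit sequence of levels. We then prove the quantization conjectures for every simple Lie algebra.

\subsection{Overview of the previous work}
Write $k=\nu^{-1}-h^\vee$, and let $K_\nu(\g)$ be the joint kernel of the screening operators in the vacuum Wakimoto module. Theorem 1 of \cite{FF2} states that $K_\nu(\g)=V_k$ for generic $\nu$; see also \cite[Prop.~8.2]{Fr} and \cite{Ge}. The equality is known for $\nu\notin\Q$, where Wakimoto modules with integral weights are contragredient Verma modules \cite{ACL,FN}. A similar identification is available at negative level \cite{Ga}, so the case $\nu<0$ below may be familiar to experts. For $\sw_2$ the Wakimoto modules of rational level were analyzed in \cite{BF}.

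Adding a screening operator for the affine root amounts to perturbing the theory by the adjoint primary field $\Phi(x,z)$, $x\in\h$. Conjectures 1 and 2 of \cite{FF2} predict that, besides the Heisenberg ones, there are exactly $\ell=\on{rk}\g$ local integrals of motion of each positive spin. The introduction to \cite{FF3} refers to \cite{FF2} for their existence, but only the classical limit is proved there. Quantum integrals of low spin were found in \cite{Fa} for $\sw_2$ and in \cite{FGHM} for general $\g$.

\subsection{The present work}
Let $r^\vee\in\{1,2,3\}$ be the lacing number of $\g$. The following table compares Theorem \ref{kernel} with the simplicity criterion of Gorelik and Kac \cite{GK}.

\medskip
\begin{center}
\begin{tabular}{|l|l|l|}
\hline
$\nu\neq0$ & $V_k$ & $K_\nu(\g)$\\
\hline\hline
$\nu\notin\Q_{>0}$, or $\nu\in r^\vee\Z_{>0}$ & simple & equal to $V_k$\\
\hline
$\nu\in\Q_{>0}\setminus\Z$ & not simple & larger than $V_k$\\
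\hline
$\nu\in\Z_{>0}\setminus r^\vee\Z$ & not simple & not decided here\\
\hline
\end{tabular}
\end{center}
\medskip

\noindent The last row is empty if $\g$ is simply-laced.

For the first row we show that at every level $V_k$ is an intersection of $\ell$ subalgebras of rank one. This is an affine analogue of the description of $\mc W$--algebras by Virasoro algebras in \cite[Appendix B]{BFN}. For the second row we compose the multiple screening operators of \cite{TK,Fe} along the longest element of the Weyl group. The choice of this composition is suggested by the action of the small quantum group by screening operators (cf.\ \cite{Le}), but the proof does not use that action.

Theorem \ref{im} describes the local integrals of motion for every $x\in\h$ and shows that they commute. For regular $x$ the answer is the conjectured one. As in the treatment of Toda theories in \cite{FF1}, we deform from the classical limit and use an involution to rule out obstructions. The involution we need is the Chevalley involution, which the Wakimoto realization hides. We therefore use a short complex of Weyl modules, whose differentials are ordinary residues. This complex exists for $\g\ne\sw_2$. We reach $\sw_2=\so_3$ by interpolating $\so_N$ in $N$, in the spirit of \cite{De}.

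\section{Wakimoto realization}\label{wak}

Let $\g=\n_-\oplus\h\oplus\n_+$ be a simple Lie algebra, with the inner product for which long roots have square $2$. Fix $\nu\in\C^\times$ and put
$$k=\nu^{-1}-h^\vee,\qquad \nu_i=\nu(\al_i,\al_i)/2 .$$
Thus $\nu_i$ equals $\nu$ or $\nu/r^\vee$.

Let $M$ be the vertex algebra generated by the fields $a_\al(z),a^*_\al(z)$ attached to homogeneous coordinates on the group $N_+$. The right action of $e_i$ on $N_+$ defines a current $e^R_i(z)$. The algebra $M$ and these currents do not depend on the coordinates \cite[Remark 2.1]{FF2}. Let $\pi_\la$ be the Fock module over
$$[b_i(m),b_j(n)]=m\nu(\al_i,\al_j)\delta_{m,-n}$$
with $b_i(0)=\nu(\la,\al_i)$, and let $W_\la=M\otimes\pi_\la$. We identify all the $W_\la$ as graded spaces. The component of degree $0$ is $\C[N_+]$. Put
$$\Gamma_i(z)=\exp\Big(\sum_{n<0}\frac{b_i(n)}{n}z^{-n}\Big)\exp\Big(\sum_{n>0}\frac{b_i(n)}{n}z^{-n}\Big),\qquad X_i(z)=z\,e^R_i(z)\Gamma_i(z).$$
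The $i$th screening current from $W_\la$ to $W_{\la-\al_i}$ is $z^{-\nu(\la,\al_i)}e_i^R(z)\Gamma_i(z)$. Its residue $G_i:W_0\to W_{-\al_i}$ is the constant term of $X_i(z)$.

We use the following facts from \cite{FF2,Fr}. There is a homomorphism of vertex algebras $V_k\to W_0$. It makes $W_\la$ a $\G$--module with highest weight $\la$, on which the translation operator $\pa$ is the Sugawara operator $L_{-1}$. The $G_i$ are homomorphisms of $\G$--modules and vanish on $V_k$.

Let $K_\nu(\g)=\bigcap_i\on{Ker}G_i$. Let $J_\nu(\g)$ be the joint kernel of the operators induced by the $G_i$ on the quotient of $W_0[z^{\pm1}]$ by the constants and the image of $\pa+\pa_z$. The same quotient of $V_k[z^{\pm1}]$ is the Lie algebra $U_k(\G)_{\on{loc}}$.

\begin{thm}\label{kernel}
{\em (a)} If $\nu\notin\Q_{>0}$ or $\nu\in r^\vee\Z_{>0}$, then $K_\nu(\g)=V_k$ and $J_\nu(\g)\simeq U_k(\G)_{\on{loc}}$.

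{\em (b)} If $\nu\in\Q_{>0}\setminus\Z$, then $K_\nu(\g)$ has an infinite-dimensional homogeneous component, so $K_\nu(\g)\neq V_k$.

In particular, for simply-laced $\g$ we have $K_\nu(\g)=V_k$ if and only if $V_k$ is simple.
\end{thm}

The last assertion uses \cite{GK}: for $k\ne-h^\vee$, the algebra $V_k$ fails to be simple exactly when $r^\vee(k+h^\vee)$ is a positive rational number not of the form $1/m$, $m\in\Z$.

\medskip
\noindent{\em Example.} For $\sw_2$ we have $e^R=-a$ and
$$e=a,\qquad h=-2:\!aa^*\!:+\nu^{-1}b,\qquad f=-:\!aa^*a^*\!:+k\,\pa a^*+\nu^{-1}ba^* .$$
The currents $e$ and $h$ commute with the screening current. The commutator of $f(n)$ with it is a constant multiple of $\pa_z\big(z^{n-\nu(\la,\al)}\Gamma(z)\big)$; see \cite[Sect.~7]{Fr}.
\medskip

Filter $W_0$ by giving the $a_\al(n)$ and $b_i(n)$ order $1$ and the $a^*_\al(n)$ order $0$. Write $\JJ_m$ for the scheme of $m$--jets. Then $\on{gr}W_0=\C[\JJ_\infty Y]$, where $Y=T^*N_+\times\h\simeq N_+\times\mf b_-$. The symbols of the currents of $\G$ are the components of the map
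$$\mu:Y\to\g,\qquad (n,y)\mapsto\on{Ad}(n)y .$$
This map is generically \'etale. Hence $V_k\to W_0$ is injective for all $\nu$, and $\on{gr}V_k=\C[\JJ_\infty\g]$ is embedded in $\on{gr}W_0$ by $\mu$.

\section{Reduction to rank one}

\subsection{The case of $\sw_2$}
Write $\Gamma(z)=\sum_n\Gamma_nz^{-n}$, and let $\mathsf p(\cdot)$ be the partition function.

\begin{lem}\label{det}
The determinant of $\Gamma_0$ on the degree $d$ part of the Fock space is
$$\prod_{m,n\ge1}\left(\frac{n-(m+1)\nu}{n-(m-1)\nu}\right)^{\mathsf p(d-mn)}.$$
It is non-zero if $\nu\notin\Q_{>0}$ or $\nu\in\Z_{>0}$.
\end{lem}

\begin{proof}
Give $\pi_\la$ the Virasoro action of central charge $13-6\nu-6\nu^{-1}$ for which $z^{-\nu(\la,\al)}\Gamma(z)$ is primary of weight $1$. Put $P=(\la,\al)+1-\nu^{-1}$. The lowest conformal weight of $\pi_\la$ depends only on $P^2$. By \cite{FFu,TK}, the canonical map $\varphi_P$ from the Verma module to $\pi_\la$ has determinant
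$$C\prod_{m,n\geq1}(P-m+n\nu^{-1})^{\mathsf p(d-mn)}$$
in degree $d$, where $C\ne0$ does not depend on $P$.

For $P=1$ the primary field is $z^{-1}\Gamma(z)$, and it takes values in the module with $P=-1$. Its residue $\Gamma_0$ is therefore a Virasoro homomorphism that fixes the generating vector. Thus $\Gamma_0\varphi_1=\varphi_{-1}$. This proves the formula for irrational $\nu$, and hence as an identity of rational functions.

If $\nu\notin\Q_{>0}$, no factor vanishes. At $\nu\in\Z_{>0}$ the numerator vanishes to order $\sum_{a\ge2}\mathsf p(d-a(a-1)\nu)$ and the denominator to order $\sum_{a\ge1}\mathsf p(d-a(a+1)\nu)$. These two numbers are equal.
\end{proof}

\begin{prop}\label{rankone}
If $\nu\notin\Q_{>0}$ or $\nu\in\Z_{>0}$, then $K_\nu(\sw_2)=V_k$.
\end{prop}

\begin{proof}
We have $G_1=-\sum_na(n)\Gamma_{-n}$. Assign to a monomial the number of its factors $a(-n)$ minus the number of its factors $a^*(-n)$, counting only $n>0$. This number is bounded in each degree. The term $a(0)\Gamma_0$ preserves it, and all the other terms raise it by $1$. The operator $a(0)=\pa/\pa a^*(0)$ is surjective, and $\Gamma_0$ is bijective by Lemma \ref{det}. So $G_1$ is surjective.

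With respect to degree and $\h$--weight, the kernel of $G_1$ therefore has character $(1-e^{-\al})\on{ch}W_0=\on{ch}V_k$. Since it contains $V_k$, it equals $V_k$.
\end{proof}

\subsection{General case}
Fix $i$ and write $N_+=U_iN_i$, where $N_i=\exp(\C e_i)$ and $U_i$ is generated by the other positive root subgroups. In coordinates adapted to this product,
$$W_0=M'\otimes\pi^\perp\otimes W_0^{\sw_2}.$$
Here $M'$ is attached to $U_i$, the factor $\pi^\perp$ to $\al_i^\perp\subset\h$, and $W_0^{\sw_2}$ has parameter $\nu_i$. The operator $G_i$ is the screening operator of the last factor. Let $V^{(i)}\subset W_0$ be obtained by replacing the last factor with its affine $\sw_2$ subalgebra.

\begin{prop}\label{inter}
For every $\nu\ne0$ we have $V_k=\bigcap_iV^{(i)}$.
\end{prop}

\begin{proof}
For irrational $\nu$ we have $V_k\subset\on{Ker}G_i=V^{(i)}$ by Proposition \ref{rankone}. The inclusion extends to all $\nu$ by continuity, because $V^{(i)}$ has constant character.

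For the reverse inclusion, let $\mf p_i\supset\mf b_-$ be the $i$th minimal parabolic subalgebra and put $Y_i=U_i\times\mf p_i$. The map $\mu$ factors as $Y\to Y_i\to\g$, where the first arrow is $(un,y)\mapsto(u,\on{Ad}(n)y)$. This arrow is the product of the identity of $T^*U_i$ and the map $\mu$ of the Levi subalgebra. Hence $\on{gr}V^{(i)}=\C[\JJ_\infty Y_i]$. By induction on the order, it is enough to prove the following: {\em a function $f$ on $\JJ_mY$ which comes from every $\JJ_mY_i$ comes from $\JJ_m\g$.}

The varieties $Y$ and $Y_i$ are open in the Grothendieck resolution $\widetilde\g$ and in its parabolic version $\widetilde\g_i$. Over the regular semisimple locus, $\widetilde\g\to\g$ is an \'etale Galois cover whose group is the Weyl group, and $\widetilde\g_i=\widetilde\g/s_i$. Jets commute with \'etale base change, so the same is true of the jet schemes. Since $f$ is fixed by every $s_i$, it is the pull-back of a rational function $F$ on $\JJ_m\g$.

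Let $\Omega\subset\g$ be the union of the images of the \'etale loci of the maps $Y_i\to\g$. Then $F$ is regular at all jets based in $\Omega$. It remains to show that $\g\setminus\Omega$ has codimension at least $2$, for then $F$ is regular on the affine space $\JJ_m\g$.

The set $\Omega$ is open and stable under the Borel subgroup $B_+$. It contains every $y\in\h$ on which no positive root other than $\al_i$ vanishes, because $Y_i\to\g$ is \'etale at $(1,y)$. An irreducible hypersurface component of $\g\setminus\Omega$ would be defined by a $B_+$--semi-invariant polynomial $\phi$. If $\phi$ has non-zero weight, it vanishes on $\h$, which meets $\Omega$. If $\phi$ has weight zero, it is $\g$--invariant. Its zero set in $\h$ is then a Weyl-invariant hypersurface without regular points. Such a hypersurface contains some $\on{Ker}\al_i$, which again meets $\Omega$. Both cases are impossible.
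\end{proof}

\begin{proof}[Proof of Theorem \ref{kernel}(a)]
Each $\nu_i$ satisfies the hypothesis of Proposition \ref{rankone}. Hence $\on{Ker}G_i=V^{(i)}$, and $K_\nu(\g)=V_k$ by Proposition \ref{inter}.

Let $G=\bigoplus_iG_i$, and let $H$ be either $\bigoplus_iW_{-\al_i}$ or the cokernel of $G$. We claim that $\pa$ is injective on $H$. In positive degree this follows from the representation theory of $\langle L_0,L_{\pm1}\rangle$, since $L_0$ is the degree. If $v$ has degree $0$ and $\pa v=0$, then $A(0)v=A(1)\pa v=0$ for all $A\in\g$. But $0$ is not a weight of $H$ in degree $0$, so $v=0$.

Looking at the highest power of $z$, we see that $\pa+\pa_z$ is injective on $H[z^{\pm1}]$. Thus $GP=(\pa+\pa_z)Q$ forces $Q=GP'$, and then $P-(\pa+\pa_z)P'\in V_k[z^{\pm1}]$. Likewise $(\pa+\pa_z)P'\in V_k[z^{\pm1}]$ forces $GP'=0$. These two statements give $J_\nu(\g)\simeq U_k(\G)_{\on{loc}}$.
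\end{proof}

\section{Positive rational levels}

\subsection{Multiple screening operators}
Let $\nu>0$. On the torus $|z_1|=\dots=|z_m|=1$, let $d\omega$ be the probability measure with density proportional to $\prod_{a<b}|z_a-z_b|^{2\nu_i}$. For a symmetric Laurent polynomial $f$ put
$$G_i^m[f]=\int f(z_1,\dots,z_m):\!X_i(z_1)\cdots X_i(z_m)\!:d\omega .$$
The normal ordering concerns only the $b_i(n)$, since the modes of $e_i^R(z)$ commute. The matrix elements of the integrand are homogeneous symmetric Laurent polynomials. So $G_i^m[f]$ is a well-defined operator which depends continuously on $\nu$. If $f$ has degree $-d$, it raises the degree by $d$.

The next lemma goes back to \cite{TK,Fe,BF}. We include a proof in the form that we need.

\begin{lem}\label{multi}
{\em (i)} If $\langle\la+\rho,\al_i^\vee\rangle=m$, then $G_i^m[1]:W_\la\to W_{\la-m\al_i}$ commutes with $\G$. It acts on $\C[N_+]$ as $(e_i^R)^m$.

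{\em (ii)} If $\nu_i=q/p$ in lowest terms and $p\ge2$, then
$$G_i\circ G_i^{p-1}[(z_1\cdots z_{p-1})^{-q}]=0 .$$
\end{lem}

\begin{proof}
(i) Since $V_k\subset V^{(i)}$, we may assume that $\g=\sw_2$. The product of $m$ screening currents on $W_\la$ equals $:\!\prod_a z_a^{-1}X(z_a)\!:$ multiplied by
$$\prod_{a<b}(z_a-z_b)^{2\nu}\prod_az_a^{-(m-1)\nu}.$$
On the torus this function is $\prod_{a<b}|z_a-z_b|^{2\nu}$ up to a locally constant factor. By the Example in Sect.~\ref{wak}, the commutator of the integrand with $\G$ is a sum of derivatives of Laurent polynomials times this density. It integrates to zero because $\nu>0$. The matrix elements of the integrand between vectors of degree $0$ are those of $e^R(0)^m$.

(ii) We have $\Gamma_i(w)\Gamma_i(z)=(1-z/w)^{2\nu_i}:\!\Gamma_i(w)\Gamma_i(z)\!:$. As $\nu_i>0$, we may compute the constant term in $w$ on the unit circle. Write $w=e^{\mathrm i\phi_0}$ and $z_a=e^{\mathrm i\phi_a}$ with $\phi_0<\phi_a<\phi_0+2\pi$. Using $q=p\nu_i$, we get
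$$\prod_az_a^{-q}(1-z_a/w)^{2\nu_i}=\text{const}\cdot\Big(w\prod_az_a\Big)^{-q}\prod_a|w-z_a|^{2\nu_i}\cdot e^{\mathrm i\nu_i(\phi_0+\dots+\phi_{p-1})}.$$
Apart from the last factor, the whole integrand is now symmetric in the $p$ points. Passing the role of $w$ to the next point on the circle multiplies the last factor by $e^{2\pi\mathrm i\nu_i}$. This is a non-trivial $p$th root of unity, so the symmetrized integrand is zero.
\end{proof}

\subsection{Proof of Theorem \ref{kernel}(b)}
Let $\nu^0\in\Q_{>0}\setminus\Z$, and write $\nu^0_i=q_i/p_i$ in lowest terms. Then $p_i\ge2$, and $p_i$ depends only on the length of $\al_i$. The weight $\eta=\sum_i(p_i-1)\omega_i$ is thus regular dominant, and $w_0\eta=-\eta$.

For a reduced expression $w_0=s_{i_N}\cdots s_{i_1}$, denoted by $\is$, put
$$m_a=\langle s_{i_{a-1}}\cdots s_{i_1}\eta,\al_{i_a}^\vee\rangle,\qquad \Lambda_\is=G_{i_N}^{m_N}[1]\circ\dots\circ G_{i_1}^{m_1}[1].$$
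We have $m_N=p_{i_N}-1$ and $\sum_am_a\al_{i_a}=2\eta$. In particular, the number of integration variables of each color $i$ does not depend on $\is$. Let $f$ be a Laurent polynomial in all these variables, symmetric in those of each color. Inserting $f$ in the integrals defines an operator $\Lambda_\is[f]$, with $\Lambda_\is[1]=\Lambda_\is$.

\begin{lem}\label{braid}
For all $\nu>0$ the operator $\Lambda[f]=\Lambda_\is[f]$ does not depend on $\is$.
\end{lem}

\begin{proof}
By Lemma \ref{multi}(i), $\Lambda_\is$ is a homomorphism $W_{\eta-\rho}\to W_{-\eta-\rho}$. It acts on $\C[N_+]$ as $D=(e^R_{i_N})^{m_N}\cdots(e^R_{i_1})^{m_1}$, and $D$ is independent of $\is$ by Verma's identities \cite[39.3]{Lu}.

Suppose that $\Lambda_\is\ne\Lambda_{\is'}$. Then the image of the difference contains a singular vector of some degree $d>0$ and integral weight $\xi$. The Sugawara formula for $L_0$ gives $|\xi+\rho|^2-|\eta|^2=2d/\nu$, so $\nu$ is rational. Hence $\Lambda_\is=\Lambda_{\is'}$ for irrational $\nu$, and for all $\nu>0$ by continuity.

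Choose linear combinations $\beta_i(n)$ of the $b_j(n)$ such that $[\beta_i(n),X_j(z)]=\delta_{ij}z^nX_j(z)$ for $n\ne0$. Then
\begin{equation}\label{shift}
[\beta_i(n),\Lambda_\is[f]]=\Lambda_\is[\mathsf s_{i,n}f],\qquad n\neq0,
\end{equation}
where $\mathsf s_{i,n}$ is the $n$th power sum of the variables of color $i$. These power sums generate the ring of all $f$, and the lemma follows.
\end{proof}

Now let $\nu=\nu^0$. Let $f_+$ be the product of all the variables, those of color $i$ being raised to the power $q_i$. Put $\Lambda^-=\Lambda[f_+^{-1}]$, regarded as an operator with values in $W_0$.

For each $i$ there is a reduced expression with $i_N=i$. The leftmost factor of $\Lambda^-$ is then the operator of Lemma \ref{multi}(ii), so $G_i\Lambda^-=0$. Thus the image of $\Lambda^-$ lies in $K_\nu(\g)$.

The monomial $f_+$ is a polynomial in the $\mathsf s_{i,n}$ with $n>0$. Let $E$ be the same polynomial in the $\beta_i(n)$. These operators kill every $v\in\C[N_+]$, so \eqref{shift} gives
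$$E\Lambda^-v=\Lambda[1]v=Dv .$$
The operator $D$ is surjective on $\C[N_+]$, being dual to multiplication by a non-zero element of the domain $U(\n_+)$. Hence $\Lambda^-(\C[N_+])$ is infinite-dimensional. It lies in the component of $K_\nu(\g)$ of degree $\deg f_+$. All homogeneous components of $V_k$ are finite-dimensional, so the proof is complete.\qed

\begin{rem}
If $\nu\in\Z_{>0}\setminus r^\vee\Z$, then $p_i=1$ for the long simple roots, and Lemma \ref{multi}(ii) does not apply to them. We expect that $K_\nu(\g)\ne V_k$ at these levels too, but we have not proved it.
\end{rem}

\section{Integrals of motion of the deformed CFT}

From now on $\nu$ is irrational. For a finite-dimensional $\g$--module $E$, let $\V(E)$ be the induced $\G$--module of level $k$, with $\pa=L_{-1}$. It has no singular vectors of positive degree. We write $V=V_k=\V(\C)$, and $V_n$ now denotes the component of $V$ of degree $n$. The primary field attached to $y\in\g\subset\V(\g)$ is
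$$\Phi(y,z):V\to\V(\g)((z)),\qquad \Phi(y,z)P=e^{z\pa}Y(P,-z)y .$$

Let $\int P$ be the class of $P$ in $V/\pa V$. This quotient is a Lie algebra with bracket $[\int P,\int P']=\int P_{(0)}P'$. Fix $x\in\h$. The space of {\em local integrals of motion of spin $s$} is
$$I_s=\Big\{\int P\in V_{s+1}/\pa V_s\ \Big|\ \Res_z\Phi(x,z)P\in\pa\V(\g)\Big\}.$$
An equivalent condition is $P_{(0)}x\in\pa\V(\g)$.

Let $\li$ be the centralizer of $x$, let $\z$ be the center of $\li$, and put $\m=[x,\g]$. Let $V(\li)\subset V$ be the vertex subalgebra generated by $\li$. Its commutant is $V^{\li[t]}$. Let $\sigma$ be the Chevalley involution, which acts on $\h$ as $-1$.

\begin{thm}\label{im}
Let $\g$ be a simple Lie algebra and $x\in\h$. For all $\nu$ outside a countable set and all $s\geq1$,
$$I_s=V(\li)_{s+1}/\pa V(\li)_s\ \oplus\ I'_s,\qquad \dim I'_s=\dim\z,$$
where $I'_s$ consists of the integrals of motion with densities in $V^{\li[t]}$. The involution $\sigma$ acts on $I'_s$ as $(-1)^{s+1}$, and $[I'_s,I'_{s'}]=0$ for all $s,s'\ge1$.
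\end{thm}

Let us compare this with \cite[Sect.~6]{FF2}. There $x$ is a vector of weight $0$ in the contragredient Verma module whose highest weight is the maximal root $\theta$, and the screening currents are meant to satisfy the Serre relations of $\G$. These relations cut out the submodule $\g$, so they say that $x\in\h$. The additional screening operator $G_0:W_0\to W_\theta$ restricts on $V$ to $\Res_z\Phi(x,z)$. The operator $\pa$ is injective on $W_\theta/\V(\g)$, where $L_0$ has irrational eigenvalues. Together with Theorem \ref{kernel}(a), this identifies $\bigoplus_sI_s$ with the joint kernel of $G_0,\dots,G_\ell$ modulo total derivatives. As in the complexes of \cite[Sect.~6]{FF2}, the densities do not depend explicitly on $z$.

If $x$ is regular, then $\li=\z=\h$ and $V^{\li[t]}$ is the parafermion algebra. We obtain:

\begin{cor}
Conjecture 1 of \cite{FF2} holds, and Conjecture 2 holds for every regular $x\in\h$.
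\end{cor}

Regularity is not assumed in \cite{FF2}, but it is needed: for singular $x$ the whole of $V(\li)$ contributes.

\begin{cor}
For every $k\in\C$ there are subspaces of $V_{s+1}/\pa V_s$, $s\ge1$, of dimension $\dim\z$, which commute with each other and with the currents of $\li$.
\end{cor}

\begin{proof}
In a PBW basis the spaces $V_{s+1}/\pa V_s$ do not depend on $k$, and the bracket is polynomial in $k$. The subspaces $I'_s$ depend rationally on $k$. Take their limits in the Grassmannians.
\end{proof}

The rest of the paper is devoted to the proof of Theorem \ref{im}.

\section{The complex}

Put $\g_+=\g\otimes t\C[t]$. We call the $t$--degree on $\bigwedge^*\g_+^*$ the {\em weight}. By \cite{GL}, $H^j(\g_+)$ is a sum of irreducible $\g$--modules indexed by the minimal coset representatives of length $j$ in the affine Weyl group. On the part of weight $w$, the Casimir element acts as $w$ times its value on $\g$. We need three consequences.
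\begin{itemize}
\item $H^j(\g_+)^\g=0$ for $j>0$.
\item $H^1(\g_+)=\g$ has weight $1$.
\item If $\g\ne\sw_2$, then $H^2(\g_+)=R:=\bigwedge^2\g/\g$ has weight $2$.
\end{itemize}
For the last one, note that the representatives of length $2$ are the $s_0s_i$ with $i$ adjacent to $0$, and they have weight $1-\langle\al_i,\al_0^\vee\rangle$. Whenever $R$ appears below, we assume that $\g\ne\sw_2$.

\subsection{The differentials}
Let $T^a,T_a$ be dual bases of $\g$, and put $\mathsf C=\sum_aT^a\otimes T_a$. Let $\varpi:\g\otimes E\to E'$ be a map of finite-dimensional $\g$--modules with $\varpi\circ\mathsf C=0$. By \cite[Ch.~3]{EFK} there is a unique series $\Phi(y,z)=\sum_n\Phi_n(y)z^{-n}$, linear in $y\in\g$, where $\Phi_n(y):\V(E)\to\V(E')$ lowers the degree by $n$, such that
\begin{equation}\label{prim}
[A(m),\Phi(y,z)]=z^m\Phi([A,y],z),\qquad \Phi_0(y)e=\varpi(y\otimes e)\quad(e\in E).
\end{equation}
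It satisfies the operator Knizhnik--Zamolodchikov equation
\begin{equation}\label{kz}
\pa_z\Phi(y,z)=[\pa,\Phi(y,z)]=\nu\sum_a:\!T^a(z)\Phi([T_a,y],z)\!: .
\end{equation}
For $(E,E')=(\C,\g)$ this is the field of the previous section, which we now call $\Phi^0$. We can also take $(E,E')=(\g,R)$ with the natural projection $\varpi$. Indeed, $\varpi\circ\mathsf C=0$ because the Casimir element is twice as large on $R$ as on $\g$. Call the resulting field $\Phi^1$.

Put $E_0=\C$, $E_1=\g$, $E_2=R$, and shift the grading of $\V(E_j)$ so that $E_j$ has degree $j$. The operators
$$d^j=\nu^{-1}\Res_z\Phi^j(x,z):\V(E_j)\to\V(E_{j+1}),\qquad j=0,1,$$
preserve the degree and commute with $\pa$ and with $\li[t^{\pm1}]$. Since $\sigma x=-x$, they also commute with the involution $\tau$ defined as $(-1)^j\sigma$ on $\V(E_j)$.

\begin{lem}\label{dsq}
$d^1d^0=0$.
\end{lem}

\begin{proof}
Put $T(y,y')=\Phi^1(y,z)\Phi^0(y',w)+\Phi^1(y',w)\Phi^0(y,z)$. By \eqref{kz},
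$$\Phi^1(y,z)\Phi^0(y',w)\one=e^{w\pa}\Phi^1(y,z-w)y',$$
and the component of this vector in $R$ is the constant $\varpi(y\otimes y')$. As $\varpi$ is skew-symmetric, $T(y,y')\one$ has no component in $R$.

Suppose that some $T(y,y')\one$ is non-zero, and choose a non-zero homogeneous component of the smallest possible degree. By \eqref{prim} its coefficients are killed by $\g_+$. This is impossible, since $\V(R)$ has no singular vectors outside $R$. So $T(y,y')\one=0$, and then $T(y,y')=0$ by \eqref{prim}. Now put $y=y'=x$ and take both residues.
\end{proof}

\subsection{Integral form}
Let $\OO$ be the ring of rational functions of $\nu$ regular at $\nu=0$. Treat $\nu$ as a variable, and let $C^j$ be the $\OO$--span of the monomials in the $\nu A(-n)$, $n>0$, applied to $E_j$. It is stable under $\g[t]$ and under
$$\pa=\sum_a\sum_{n\ge0}\nu T^a(-n-1)T_a(n).$$

Let $\A$ be the ring of differential polynomials in a $\g$--valued variable $u$. Then $C^j/\nu C^j=\A\otimes E_j$, where $\nu A(-n-1)$ becomes $(A,u^{(n)})/n!$. The operator $\pa$ becomes $\nabla=\pa+u$, with $u$ acting on $E_j$.

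\begin{lem}\label{lattice}
We have $d^jC^j\subset C^{j+1}$. Modulo $\nu$, the operator $d^0$ is the derivation $\A\to\A\otimes\g$ with $d^0(A,u^{(n)})=\nabla^n[x,A]$, and $d^1(f\otimes y)=\varpi(d^0f\otimes y)$.
\end{lem}

\begin{proof}
For $e\in E_j$ write $\Phi^j(y,z)e=\sum_{n\ge0}F_n(y\otimes e)z^n$. Equation \eqref{kz} gives
$$F_n\big((n-\nu\mathsf C)(y\otimes e)\big)=\sum_{m=1}^n\sum_a\nu T^a(-m)F_{n-m}([T_a,y]\otimes e).$$
For $n>0$ the operator $n-\nu\mathsf C$ is invertible over $\OO$, so $F_n$ takes values in $C^{j+1}$. Modulo $\nu$ the recursion does not involve $e$. Therefore
$$\Phi^0(y,z)\one\equiv e^{z\nabla}y,\qquad \Phi^1(y,z)e\equiv\varpi(e^{z\nabla}y\otimes e).$$
By \eqref{prim}, $\Phi^j(y,z)$ maps $C^j$ to $C^{j+1}((z))$ and is $\A$--linear modulo $\nu$. Finally, $d^jE_j=0$ and
\begin{equation}\label{rec}
d^j(\nu A(-n)v)=\nu A(-n)d^jv+\Res_z z^{-n}\Phi^j([x,A],z)v .
\end{equation}
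The lemma follows by induction on the length of a monomial.
\end{proof}

To separate off $V(\li)$, put
$$B^j=\Big(C^j\Big/\sum_{A\in\li,\,n>0}\nu A(-n)C^j\Big)^{\li}.$$
The operators $d^j,\pa,\tau$ act on these spaces. By the PBW theorem $B^j$ is free over $\OO$, and $B^j/\nu B^j=(\B\otimes E_j)^\li$. Here $\B$ is the quotient of $\A$ by the $\li$--component of $u$ and its derivatives.

At irrational $\nu$ the module $\V(E_j)$ is a direct sum of Weyl modules over the affinization of $\li$. Hence the natural map from $\V(E_j)^{\li[t]}$ to the specialization of $B^j$ is an isomorphism. It commutes with $d^j$, $\pa$ and $\tau$.

\begin{lem}\label{inj}
Let $E$ be a finite-dimensional $\g$--module. The kernel of $\nabla$ on $\A\otimes E$, and on $(\B\otimes E)^\li$, is $E^\g$.
\end{lem}

\begin{proof}
Let $\nabla f=0$. If the highest derivative of $u$ in $f$ has order $n\geq0$, then $\pa f$ involves order $n+1$ and $u\cdot f$ does not. So $f\in E$ and $u\cdot f=0$. In the second case this says that $\m f=0$, and $\li f=0$ by assumption.
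\end{proof}

Fix $s\geq1$. By Lemma \ref{inj}, the $\OO$--modules
$$\wh C^j=C^j_{s+1}/\pa C^j_s,\qquad \wh B^j=B^j_{s+1}/\pa B^j_s$$
are free of finite rank. They form complexes, and $I_s$ is the kernel of $d^0$ on the specialization of $\wh C^0$. We denote the reductions of these complexes modulo $\nu$ by $\wh C_{\rm cl}$ and $\wh B_{\rm cl}$.

\section{Classical limit}

We compute the cohomology of $\wh C_{\rm cl}$ and $\wh B_{\rm cl}$ by comparison with a Chevalley complex. For regular $x$ this is a version of the computation in \cite{FF2}.

\subsection{The Chevalley complex}
Let $\CC=\A\otimes\bigwedge^*\g_+^*$, and let $c=\sum_{n>0}c_nt^n$, with $c_n\in\g$, be the odd coordinate on $\g_+$. Give $u^{(n)}$ degree $n+1$ and $c_n$ degree $n$. Extend $\pa$ to an even derivation of $\CC$, and define an odd derivation $d$, by
\begin{equation}\label{ghost}
\pa c_n=-[u,c_n]-[x,c_{n+1}],\qquad du^{(n)}=\pa^n[c_1,x],\qquad dc=\tfrac12[c,c].
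\end{equation}
Both $d\pa c$ and $\pa dc$ equal $[[x,c_1],c]-\frac12[u+t^{-1}x,[c,c]]$. Hence $d$ commutes with $\pa$. The derivation $d^2$ commutes with $\pa$ and kills $u$ and $c$, so $d^2=0$.

The differential $d$ preserves the degree, and $\pa$ raises it by $1$. Both commute with $\li$ and with the involution $\tau$ given by $u\mapsto\sigma u$, $c_n\mapsto(-1)^n\sigma c_n$. They preserve the differential ideal generated by the $\li$--component of $u$. So they act on
$$\CC'=\Big(\B\otimes\bigwedge\nolimits^*\g_+^*\Big)^\li .$$

Formulas \eqref{ghost} make sense for any subalgebra of $\g$ containing $x$, and restriction to such a subalgebra commutes with $d$ and $\pa$. We write $\A_\li$, $\li_+$ and $\z_+$ for the analogues of $\A$ and $\g_+$.

\begin{lem}\label{koszul}
Restriction induces isomorphisms
$$H^*(\CC)\simeq\A_\li\otimes H^*(\li_+),\qquad H^*(\CC')\simeq\bigwedge\nolimits^*\z_+^* .$$
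The operator $\pa$ acts as $\nabla$ on the first space and as $0$ on the second. On the part of $H^j(\CC')$ of degree $n$, the involution $\tau$ acts as $(-1)^{n+j}$.
\end{lem}

\begin{proof}
Filter by the polynomial degree in $u$ and $c$ together. The filtration is finite in each degree. The leading part of $d$ kills $c$ and sends $u^{(n)}$ to $(-\on{ad}x)^{n+1}c_{n+1}$. Since $\on{ad}x$ is invertible on $\m$, this is a Koszul differential in the $\m$--components. So restriction to $\li$ is a quasi-isomorphism, both for $\CC$ and for $\B\otimes\bigwedge^*\g_+^*$.

After restriction to $\li$ we have $du=0$ and $\pa c=-[u,c]$. This gives the statements about $\CC$. It also gives $H^*(\CC')=H^*(\li_+)^\li$, with $\pa=0$. By the K\"unneth formula and \cite{GL}, applied to the simple ideals of $\li$, this space is $\bigwedge^*\z_+^*$. Finally, $\tau$ acts on $(\z\otimes t^n)^*$ as $(-1)^{n+1}$.
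\end{proof}

\subsection{The cohomology}

\begin{lem}\label{cone}
For $j=0$, and also for $j=1$ if $\g\ne\sw_2$, there is a $\tau$--equivariant exact sequence
$$0\to H^j(\CC)_{s+1}/\pa H^j(\CC)_s\to H^j(\wh C_{\rm cl})\to\on{Ker}\big(\pa|_{H^{j+1}(\CC)_s}\big)\to0 .$$
The same holds with $\CC'$ and $\wh B_{\rm cl}$ in place of $\CC$ and $\wh C_{\rm cl}$.
\end{lem}

\begin{proof}
Let $T$ be the cone of $\pa:\CC_s\to\CC_{s+1}$, so that $T^j=\CC^j_{s+1}\oplus\CC^{j+1}_s$. The sequence holds with $H^j(T)$ in the middle. It remains to identify $H^j(T)$.

Filter $T$ by the weight. The weight-preserving part of $d$ is the differential of $\bigwedge^*\g_+^*$, and that of $\pa$ is $\nabla$. By Lemma \ref{inj}, $\nabla$ is injective on $\A\otimes H^*(\g_+)$ in degree $s\geq1$. So the first term of the spectral sequence in cohomological degree $j$ is
$$(\A\otimes H^j(\g_+))_{s+1}\big/\nabla(\A\otimes H^j(\g_+))_s .$$
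For $j=0,1$, and for $j=2$ if $\g\ne\sw_2$, this space is concentrated in weight $j$. It equals $\wh C^j_{\rm cl}$ if we identify $y\in\g$ with $(y,c_1)$.

The first differential is induced by $du^{(n)}=\nabla^n[c_1,x]+(\text{higher weight})$. By Lemma \ref{lattice} it is $d^j$. For weight reasons no later differential enters or leaves degree $0$, nor degree $1$ if $\g\ne\sw_2$. The proof for $\CC'$ is the same.
\end{proof}

\begin{prop}\label{classical}
{\em (i)} $\dim H^0(\wh C_{\rm cl})=\dim(\A_\li/\pa\A_\li)_{s+1}+\dim\z$.

{\em (ii)} $H^0(\wh B_{\rm cl})\simeq(\z\otimes t^s)^*$, and $\tau$ acts on it as $(-1)^{s+1}$.

{\em (iii)} If $\g\ne\sw_2$, then $\tau$ acts on $H^1(\wh B_{\rm cl})$ as $(-1)^s$.
\end{prop}

\begin{proof}
Combine Lemmas \ref{koszul} and \ref{cone}. For (i), Lemma \ref{inj} applied to $\li$ shows that the kernel of $\nabla$ on $\A_\li\otimes H^1(\li_+)$ is $H^1(\li_+)^\li=\z_+^*$. For (ii), we have $H^0(\CC')_{s+1}=0$ and $H^1(\CC')_s=(\z\otimes t^s)^*$. For (iii), the two contributions are $H^1(\CC')_{s+1}$ and $H^2(\CC')_s$, and $\tau$ acts on both as $(-1)^s$.
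\end{proof}

\section{Quantization}

Parts (ii) and (iii) of Proposition \ref{classical} say that the classical integrals of motion and the obstructions to quantizing them have opposite parity. This leads to the following statement.

\begin{prop}\label{quant}
The kernel of $d^0:\wh B^0\to\wh B^1$ has rank $\dim\z$ over $\OO$, and $\tau$ acts on it as $(-1)^{s+1}$.
\end{prop}

The rank of a matrix over $\OO$ is at least the rank of its reduction. By Proposition \ref{classical}(ii), the kernel therefore has rank at most $\dim\z$ and lies in the stated eigenspace. We have to prove the lower bound.

\subsection{The case $\g\neq\sw_2$}
Restrict the complex $\wh B^0\to\wh B^1\to\wh B^2$ to the eigenspace $\tau=(-1)^{s+1}$. By Proposition \ref{classical}(iii), its reduction is exact in the middle. By Lemma \ref{dsq},
$$\on{rk}d^0+\on{rk}d^1\le\on{rk}\wh B^1=\on{rk}d^0_{\rm cl}+\on{rk}d^1_{\rm cl}.$$
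Each rank on the left is at least the corresponding rank on the right. Hence $\on{rk}d^0=\on{rk}d^0_{\rm cl}$, as required.\qed

\subsection{The case $\g=\sw_2$}
We may assume that $x\ne0$. Consider $\so_{n+2}$ with the form $\frac12\on{tr}$ and the level $k=\nu^{-1}-n$, and let $x$ span $\so_2\subset\so_{n+2}$. Then
$$\li=\so_2\oplus\so_n,\qquad \m=\C^2\otimes\C^n,$$
and $\z=\C x$ for $n\ne2$. For $n=1$ this is our problem, up to a rescaling of $\nu$ and $x$. Consider the map
$$\Theta:B^0_{s+1}\oplus B^1_s\to B^1_{s+1},\qquad (P,Q)\mapsto d^0P-\pa Q .$$

Symmetrization identifies $B^j$ with $\OO\otimes\big(S(t^{-1}\m[t^{-1}])\otimes E_j\big)^\li$. By classical invariant theory, for $n$ large compared with $s$ these three spaces have bases that do not depend on $n$. The basis vectors are tensors in which all the $\C^n$--indices are contracted in pairs. The same expressions define elements of $B^j$ for every $n\ge1$, although they need not be linearly independent.

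We compute $\Theta$ on such an expression by using \eqref{prim}, \eqref{rec}, the formula $\Phi^0(y,z)\one=e^{z\pa}y$, and the commutation relations. The computation is the same for all $n\geq1$. Each closed loop of indices contributes a factor $n$, and the level enters through $\nu k=1-n\nu$. So $\Theta$ is given by a matrix $\Theta(n,\nu)$ of fixed size whose entries are polynomials in $n$ and $\nu$.

At $\nu=0$ the operators are those of Lemma \ref{lattice}, together with $\nabla$. They never contract two indices of their argument with each other, so no loops arise. Thus $\Theta(n,0)$ does not depend on $n$. Let $r$ be its rank.

For all large integers $n$, the case already proved shows that $\Theta(n,\nu)$ has rank $r$ over $\OO$. Its minors of order $r+1$ therefore vanish identically in $n$ and $\nu$. In particular, $\Theta(1,\nu)$ has the same rank as its reduction, so every vector in the kernel of $\Theta(1,0)$ lifts to the kernel of $\Theta(1,\nu)$ over $\OO$.

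Take $n$ large and choose a solution $(P,Q)$ at $\nu=0$ such that $\int P$ spans $H^0(\wh B_{\rm cl})$. View it as a vector in the kernel of $\Theta(1,0)$, lift it, and evaluate the resulting expressions in $\so_3$. We obtain an element of the kernel of $d^0:\wh B^0\to\wh B^1$ for $\so_3$. Its reduction modulo $\nu$ is the restriction of $\int P$ from $\so_{n+2}$ to $\so_3$.

The isomorphism $H^0(\wh B_{\rm cl})\simeq(\z\otimes t^s)^*$ was obtained from the cone of $\pa$ by restriction to $\z$, and $\z=\C x$ for both algebras. So it is compatible with restriction from $\so_{n+2}$ to $\so_3$. Hence our element is non-zero, and Proposition \ref{quant} is proved.\qed

\subsection{Proof of Theorem \ref{im}}
Exclude the rational values of $\nu$ and, for each $s$, the finitely many values at which one of the matrices above drops rank. By Proposition \ref{classical}(i),
\begin{equation}\label{upper}
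\dim I_s\le\dim V(\li)_{s+1}/\pa V(\li)_s+\dim\z .
\end{equation}

The operator $d^0$ commutes with $\li[t^{\pm1}]$ and kills $\one$, so it kills $V(\li)$. The space $V(\li)_{s+1}/\pa V(\li)_s$ embeds in $V_{s+1}/\pa V_s$, because this is true modulo $\nu$. It is thus a subspace of $I_s$.

Proposition \ref{quant} and the identification of $B^j$ with $\V(E_j)^{\li[t]}$ provide a second subspace $I_s'\subset I_s$. It has dimension $\dim\z$, its densities lie in $V^{\li[t]}$, and $\sigma$ acts on it as $(-1)^{s+1}$. The projection onto $\wh B^0$ kills the first subspace and is injective on the classes of elements of $V^{\li[t]}$. So the sum of the two subspaces is direct, and by \eqref{upper} it is all of $I_s$. The same projection shows that $I_s'$ contains every integral of motion of spin $s$ with density in $V^{\li[t]}$.

Finally, let $\int P\in I'_s$ and $\int P'\in I'_{s'}$, with $P,P'\in V^{\li[t]}$. The operators $P_{(0)}$ and $P'_{(0)}$ commute with $\pa$ and send $x$ into $\pa\V(\g)$. Hence so does their commutator $(P_{(0)}P')_{(0)}$. The commutant is a vertex subalgebra, so $[\int P,\int P']\in I'_{s+s'}$. The involution $\sigma$ multiplies this bracket by $(-1)^{s+s'}$, but it acts on $I'_{s+s'}$ as $(-1)^{s+s'+1}$. Therefore the bracket is zero.\qed

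\end{document}
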